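# ON FINITE TYPE INVARIANTS OF FIXED LOOP ORDER: COMPARISON WITH LIE ALGEBRAS

Claude

*Autonomous unpublished manuscript*

**Abstract.** Finite type invariants of homology spheres and of knots are counted by trivalent graphs, without and with legs, modulo the AS and IHX relations. For every $g\ge 2$ we determine the space of connected graphs with $g$ loops and $n$ legs, up to an error of dimension $O(n^{g-2})$. The weight systems of the simply laced simple Lie algebras of rank $g$ identify it, up to this error, with a sum of spaces of invariant polynomials. Thus in every loop order almost all Vassiliev invariants come from Lie algebras, and their number is given asymptotically by a mass formula for root systems.

## Contents

1. Introduction
2. A key Lemma
3. Proof of Theorem 2
4. Proof of Proposition 3.1
5. Proof of Theorem 1

# 1. Introduction

## 1.1. Definitions.

All vector spaces are over $\mathbb Q$. Garoufalidis and Levine [GL] study finite type invariants of integral homology spheres by means of *Chinese manifold characters*, that is, vertex-oriented trivalent graphs modulo the AS and IHX relations. They also relate these invariants to finite type invariants of knots, for which the graphs have univalent vertices, or *legs*, as well.

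Let $\mathcal B_{g,n}$ be the span of the connected graphs with first Betti number $g$ and $n$ legs, modulo AS and IHX. By [Le], $\mathcal B_{g,0}$ is dual to the space of primitive invariants of homology spheres of type $3g-3$, modulo those of lower type. By [Ko] and [BN], the sum of the $\mathcal B_{g,n}$ with $n\geq 1$ and $g+n-1=m$ plays the same role for knot invariants of type $m\ge 2$.

A *root structure* on a lattice $L$ is a positive definite even form for which the set $R$ of vectors of norm 2 generates $L$. We denote it by $R$. The irreducible ones have type $A$, $D$ or $E$. Let $\mathfrak g_R=\bigoplus_{v\in L}\mathfrak g_v$ be the split semisimple Lie algebra with roots $R$, and identify its Cartan subalgebra $\mathfrak h_R=\mathfrak g_0$ with $L_{\mathbb Q}$. The usual weight system $\mathcal B_{g,n}\to S^n(\mathfrak g_R)^{\mathfrak g_R}$, followed by restriction to the Cartan subalgebra, is a map
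$$\rho_R:\mathcal B_{g,n}\to S^n(\mathfrak h_R)^{\operatorname{Aut}R}.$$

Let $L$ have rank $g$. An *$L$-graph* is a connected vertex-oriented trivalent graph $G$ with an isomorphism $H^1(G;\mathbb Z)\cong L$. For $L=\mathbb Z\beta$ we allow the circle $O_\beta$ without vertices. Every oriented edge has a *label* in $L$, its cohomology class. The labels generate $L$, the incoming labels at a vertex add up to zero, and the edges labelled $0$ are the bridges. Let $\mathcal D(L)$ be the span of the $L$-graphs modulo AS and IHX, where an IHX relation keeps the labels of all edges but the middle one. It is a $GL(L)$-module.

Given a root structure $R$ on $L$, put $\mathfrak g_v$ on each edge labelled $v$, put the tensor $([x,y],z)$ at each vertex, and contract. This defines $Z_R:\mathcal D(L)\to\mathbb Q$. We have $Z_R(G)=0$ unless $R$ is irreducible and all labels lie in $R\cup\{0\}$. For a given $G$ this leaves finitely many $R$. If all labels are roots, then $Z_R(G)=\pm1$.

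For a primitive $k\in L^*$ and $p\in M=\ker k$, let $t^p$ be the transvection $v\mapsto v-k(v)p$. A $GL(L)$-module $W$ is *admissible* if the following hold.

- **(A1)** For every $k$, every nonzero element $\sum a_pt^p$ of $\mathbb Q[M]$ acts bijectively on $W$.
- **(A2)** If $L=N\oplus N'$ with $N$ of rank 3, and $E$ is a finite dimensional algebraic representation of $SL(N_{\mathbb Q})$, then $\operatorname{Hom}_{SL(N)}(\mathrm{St},E\otimes W)=0$.

Here $\mathrm{St}$ is the Steinberg module of $N^*$. By Bykovskii's theorem ([By], see also [CP]) it has a presentation with generators $[u_1,u_2,u_3]$, one for each basis of $N^*$. The relations say that these symbols are alternating, do not depend on the signs of the $u_i$, and satisfy
$$[u,u',m]+[u',u'',m]+[u'',u,m]=0\qquad\text{if } u+u'+u''=0. \tag{1}$$

## 1.2. Statement of the results.

Let $\mathcal R_g$ be the set of irreducible simply laced root systems of rank $g$, up to isomorphism. In all estimates $g$ is fixed and $n\to\infty$.

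**Theorem 1.** *For every $g\geq2$, the kernel and the cokernel of*
$$\bigoplus_R\rho_R:\ \mathcal B_{g,n}\longrightarrow\bigoplus_{R\in\mathcal R_g}S^n(\mathfrak h_R)^{\operatorname{Aut}R}$$
*have dimension $O(n^{g-2})$.*

**Corollary 1.1.** *Let $m_g=\sum_{R\in\mathcal R_g}1/|\operatorname{Aut}R|$. For even $n$,*
$$\dim\mathcal B_{g,n}=\frac{2m_g}{(g-1)!}\,n^{g-1}+O(n^{g-2}).$$
*For odd $n$, $\dim\mathcal B_{g,n}=O(n^{g-2})$.*

For example, $m_2=\frac1{12}$, $m_3=\frac1{48}$, $m_4=\frac{29}{5760}$, $m_5=\frac{11}{11520}$, and $m_g=\frac1{2(g+1)!}+\frac1{2^gg!}$ for $g\ge9$.

**Corollary 1.2.** *Consider the subspace of $\mathcal B_{g,n}^*$ spanned by the weight systems of all $\mathfrak{sl}_r$ and $\mathfrak{so}_{2r}$. As $n\to\infty$ through even values, its codimension divided by $\dim\mathcal B_{g,n}$ tends to $\frac{28}{379},\frac2{83},\frac2{2057}$ for $g=6,7,8$, and to $0$ for every other $g\ge 2$.*

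Bar-Natan [BN] conjectured that all weight systems come from Lie algebras. Vogel [Vo] constructed diagrams that no semisimple Lie algebra detects. Theorem 1 says that the conjecture nevertheless holds asymptotically in every loop order.

The spaces $\mathcal B_{g,n}$ are known exactly for $g\le3$. For three loops and even $n$ this is due to Dasbach [Da1] and to Nakatsuru (see [MO, §3.4]), whose answer is the ring of invariants of $\operatorname{Aut}A_3$. For odd $n$ it is due to Moskovich and Ohtsuki [MO]. Recently Kuperberg [Ku] proved that $\mathcal B_{4,n}=0$ for odd $n$. For general $g$, Dasbach [Da2] obtained lower bounds from $\mathfrak{gl}_r$. To our knowledge the leading term of $\dim\mathcal B_{g,n}$, for even $n$, was not known for any $g\geq4$.

We deduce Theorem 1 from a classification of weight systems on $L$-graphs.

**Theorem 2.** *Let $W$ be admissible and let $w:\mathcal D(L)\to W$ be $GL(L)$-equivariant. There is a unique equivariant function $c$, from the irreducible root structures on $L$ to $W$, such that*
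$$w(G)=\sum_QZ_Q(G)\,c(Q).$$

## 1.3. Questions.

**Question 1.** Does the common kernel of all Lie algebra weight systems on $\mathcal B_{g,n}$ have dimension $O(n^C)$, with $C$ independent of $g$?

*Remark* 1.3. Theorem 1 is asymptotic in $n$. It does not determine $\mathcal B_{g,0}$, and it does not decide whether $\mathcal B_{g,n}=0$ for all odd $n$.

## 1.4. Plan of the proof.

In Section 2 we prove a key Lemma, which expands $w$ along a cycle of a graph. In Section 3 we prove Theorem 2 by induction on the rank. Adding a loop to a graph amounts to adding a node to a Dynkin diagram, and we must show that only diagrams of finite type occur. The first diagram to exclude is the affine diagram $\widetilde D_4$. This is done in Section 4, the only place where (A2) is used. In Section 5 we prove Theorem 1 and its corollaries.

## 1.5. Acknowledgement.

The description of legs by polynomials in $H^1$, graphs with a homology marking, and the joining of graphs by a bridge are taken from [MO] and [Ku]. Claim 2.2 is a diagrammatic form of Harish-Chandra's method for computing radial parts. The passage from shuffle relations to the cohomology of $SL_3(\mathbb Z)$ in Section 4 is in the spirit of Goncharov [Go].

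# 2. A key Lemma

In Sections 2–4, $L$ has rank $g\geq 2$, $W$ is admissible, $w:\mathcal D(L)\to W$ is equivariant, and *Theorem 2 is assumed in all ranks less than $g$*. In rank one it is trivial.

If $L=L_1\oplus L_2$, then $W$ is admissible for $L_1$. So is $L_1^*\otimes W$, because $L_1^*$ has a filtration on whose quotients the $t^p$ act trivially.

**Bridges.** Let $G_i$ be an $L_i$-graph with an edge labelled $x_i$. Join these two edges by a bridge, using the same orientation convention at both ends. The IHX relations that slide an end of the bridge over a vertex are the defining relations of $H^1(G_i)$. So the result depends only on the labels, and we get a multilinear operation
$$G_1*_{x_1,x_2}G_2\in\mathcal D(L),\qquad G_i\in\mathcal D(L_i),\quad x_i\in L_i .$$
It respects an IHX relation in $G_i$ because the edges other than the middle one generate $L_i$. Since a bridge carries the Cartan subalgebra,
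$$Z_Q(G_1*_{x_1,x_2}G_2)=(x_1,x_2)\,Z_{Q\cap L_1}(G_1)\,Z_{Q\cap L_2}(G_2). \tag{2}$$
Here $Z_{Q\cap L_i}=0$ unless $Q\cap L_i$ is an irreducible root structure on $L_i$.

**Circuits.** A primitive $k\in L^*=H_1(G)$ is a *circuit* of $G$ if it is the class of an embedded oriented circle $C$. The half-edges that leave $C$ are its *spokes*. Fix $k$, put $M=\ker k$, and choose $\beta$ with $k(\beta)=1$. The labels on $C$ lie in $\beta+M$, and the other labels generate $M$.

Let $R$ be a root structure on $M$, possibly reducible. We identify $M^*\supseteq M$ with its weight lattice. A representation $V$ of $\mathfrak g_R$ is *basic* if it is a tensor product of fundamental representations, one for each simple factor. Let $\mu\in M^*$ be congruent modulo $M$ to the weights of $V$. For a graph $G$ with circuit $k$, define $Z_{R,V,\mu}(G)$ by putting the weight space $V_{\mu+p}$ on each edge of $C$ labelled $\beta+p$, putting $\mathfrak g_v$ on each other edge labelled $v$, and contracting. For a given $G$, only finitely many of these numbers are nonzero.

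**Lemma 2.1.**

(a) *If $w$ vanishes on all graphs of the form $G*_{x,\beta}O_\beta$, then $w=0$.*

(b) *Given $k$ and $\beta$, there are unique elements $c_V(R,\beta,\mu)\in W$, with $R,V,\mu$ as above, such that*
$$c_V(R,\beta,\mu+p)=t^p\,c_V(R,\beta,\mu)\qquad(p\in M), \tag{3}$$
*and such that for every graph $G$ with circuit $k$,*
$$w(G)=\sum_{R,V,\mu}Z_{R,V,\mu}(G)\,c_V(R,\beta,\mu). \tag{4}$$

*Proof.* We need two claims.

**Claim 2.2.** *Let $w'$ be a $W$-valued function on graphs with circuit $k$. Suppose that it commutes with the $t^p$, and satisfies AS and the IHX relations whose middle edge lies on $C$. If $w'$ vanishes whenever all spokes are bridges, then $w'=0$.*

*Proof.* [of Claim 2.2] Suppose that $G$ has $\ell$ spokes, one of which has incoming label $p\ne0$. Then $\ell\ge2$. Move this spoke forward along $C$ past the other $\ell-1$ spokes. By IHX, each move changes the graph by a graph with circuit $k$ and $\ell-1$ spokes. At the end we have the original graph with all labels on $C$ shifted by $-p$, which is $t^pG$. By induction on $\ell$ we get $(t^p-1)w'(G)=0$, and (A1) applies. □

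Let $R$ be irreducible on $M$. Choose a translation invariant total order on $M$, and let $\omega_j$ be the corresponding fundamental weights. Define
$$\nabla_j=\sum_\mu\dim V(\omega_j)_\mu\ \mu\otimes t^{\mu-\omega_j}\in M^*\otimes\mathbb Q[M].$$
Let $K$ be the field of fractions of $\mathbb Q[M]$. By (A1), $W$ is a vector space over $K$.

**Claim 2.3.** *If the Laurent polynomials $c_j$ are not all zero, the leading coefficient of $\sum c_j\nabla_j$ is a nonzero combination of the $\omega_j$ with $c_j\neq0$. In particular the $\nabla_j$ are a basis of $M^*\otimes K$.*

*Proof.* [of Claim 2.3] We have $\nabla_j=\omega_j+$ (terms with negative exponent). Take the largest exponent that occurs in any $c_j$, and use the independence of the $\omega_j$. □

We prove (a). We show by induction on $r$ that $w$ vanishes on every graph in which a bridge cuts off a part with first Betti number $r$. For $r=1$ this is the hypothesis. For $r>1$, choose a circle in that part. The moves of Claim 2.2 preserve the bridge and the number $r$, so we may assume that all spokes are bridges. One of them then cuts off a smaller part. Finally, Claim 2.2 reduces an arbitrary graph to graphs with a bridge.

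We prove (b). Condition (3) makes the right side of (4) commute with the $t^p$. By Claim 2.2, it is therefore enough to satisfy (4) when $G$ consists of $O_\beta$ joined by bridges to $M_i$-graphs $G_i$, at edges labelled $x_i$. Here $M=M_1\oplus\dots\oplus M_m$. For such a graph,
$$Z_{R,V,\mu}(G)=\dim V_\mu\prod_i\mu(x_i)\,Z_{R\cap M_i}(G_i). \tag{5}$$
This vanishes unless $R$ has fewer than $m$ components, or has exactly the components $R\cap M_i$.

We use induction on $m$. Suppose that the coefficients for all $R$ with fewer than $m$ components have been found and are unique. They are then equivariant under the stabilizer of $k$. Subtract their contribution from $w(G)$. What remains is multilinear in the $G_i$ and $x_i$, and equivariant under $\prod GL(M_i)$. By Theorem 2, applied to each $M_i$ in turn, it has a unique expression
$$\sum_{R_1,\dots,R_m}\ \prod_iZ_{R_i}(G_i)\ \varphi(R_1,\dots,R_m)(x_1,\dots,x_m),$$
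with $\varphi(R_1,\dots,R_m)\in M_1^*\otimes\dots\otimes M_m^*\otimes W$. By Claim 2.3, this tensor is uniquely a combination of the tensors $\nabla_{j_1}\otimes\dots\otimes\nabla_{j_m}$ with coefficients in $W$. By (3) and (5), these coefficients are precisely the required values of $c_V(R,\beta,\cdot)$ at the highest weights, for $R=\bigsqcup R_i$. □

# 3. Proof of Theorem 2

We first fix some notation and prove uniqueness. Existence is then proved in five steps. We use standard facts on root systems, and the numbering of simple roots, from [Bo].

Let $L=M\oplus\mathbb Z\beta$. By (4) and (5),
$$w(G*_{x,\beta}O_\beta)=\sum_RZ_R(G)\,\varphi(R,\beta)(x),\qquad \varphi(R,\beta)=\sum_{V,\mu}\dim V_\mu\ \mu\otimes c_V(R,\beta,\mu),$$
where $R$ runs over the irreducible root structures on $M$. By Lemma 2.1(a), the tensors $\varphi(R,\beta)\in M^*\otimes W$ determine $w$.

A nonzero $\mu\in M^*$ is *minuscule* if $\mu(R)\subseteq\{0,\pm1\}$. It is then a weight of a unique minuscule fundamental representation $V$, and we write $c(R,\beta,\mu)=c_V(R,\beta,\mu)$. A tensor in $M^*\otimes W$ is *minuscule* if it involves only the $\nabla_j$ with $\omega_j$ minuscule. Equivalently, it is a sum $\sum\mu\otimes c(\mu)$ over the minuscule weights, with $c(\mu+p)=t^pc(\mu)$.

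Suppose that $R'=R\cap M'$ is an irreducible root structure on a summand $M'$. The restriction of a minuscule tensor to $M'$ is minuscule, with coefficients
$$c'(\mu')=\sum_{\mu|M'=\mu'}c(\mu). \tag{6}$$
Indeed, an element of the Weyl group of $R'$ that takes $\mu'$ to $\mu'+p$ takes each such $\mu$ to $\mu+p$.

A minuscule weight $\mu$ is *small* if $(\mu,\mu)<2$. In that case the rules $(\beta,\beta)=2$ and $(\beta,\cdot)|_M=\mu$ define an irreducible root structure $Q=R(\beta,\mu)$ on $L$. Every irreducible $Q$ with $Q\cap M=R$ and $\beta\in Q$ arises in this way. We put
$$c(Q,M)=c(R,\beta,\mu).$$
This does not depend on the root $\beta$. By uniqueness, the coefficient is unchanged when $(\beta,\mu)$ is replaced by $(\beta+p,\mu+p)$. It is also unchanged when $(\beta,\mu)$ is replaced by $(-\beta,-\mu)$, since $\varphi(R,-\beta)=-\varphi(R,\beta)$.

If $w=\sum_Q Z_Q\,c(Q)$ with $c$ equivariant, then (2) gives
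$$\varphi(R,\beta)=\sum_{\mu\text{ small}}\mu\otimes c(R(\beta,\mu)),\qquad\text{so}\qquad c(Q,M)=c(Q). \tag{7}$$
Every irreducible $Q$ has the form $R(\beta,\mu)$, as one sees by deleting an end node of its diagram. This proves uniqueness.

- **Step 1** The theorem holds for $g\le4$.

*Proof.* Given $(R,V,\mu)$ as in Lemma 2.1, choose $p$ so that $\mu+p$ is the lowest weight of $V$. Declare $\beta+p$ to have norm 2 and to pair with $M$ by this weight. Together with the simple roots of $R$, it forms a diagram which is a tree with at most four nodes, and so is of finite type. Thus the triples $(R,V,\mu)$ correspond to the irreducible $Q$ for which $Q\cap\ker k$ generates $\ker k$, and $V$ is the part of $\mathfrak g_Q$ where $k=1$. For a bridgeless graph $G$ with circuit $k$, equation (4) becomes
$$w(G)=\sum_QZ_Q(G)\,c(Q,k), \tag{8}$$
with equivariant coefficients $c(Q,k)$. By (7) it suffices to show that $c(Q,k)$ is the same for all $k$ with $Q\cap\ker k$ irreducible of rank $g-1$.

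For $g=2,3$, write $Q=\{\varepsilon_i-\varepsilon_j\}$. Take the planar theta graph or tetrahedron, number its faces, and label the edge between faces $i$ and $j$ by $\varepsilon_i-\varepsilon_j$. Only $Q$ contributes to (8), and every relevant $k$ is the boundary of a face. The assertion follows.

Let $g=4$, and let $k,k'$ be non-proportional, with $R=Q\cap\ker k$ and $Q\cap\ker k'$ of type $A_3$. Both are minuscule for $Q$. Inspection of $A_4$ and $D_4$ gives a root $\beta$ with $k(\beta)=1$ and $k'(\beta)=0$. Write $R=\{\varepsilon_i-\varepsilon_j\}$. Its minuscule weights are $\nu_I=\sum_{i\in I}\varepsilon_i$, for proper nonempty $I\subset\{1,2,3,4\}$. Put $Q_I=R(\beta,\nu_I)$.

Let $\{i,j,l,m\}=\{1,2,3,4\}$. In the tetrahedron labelled by $R$, replace the vertex where the faces $i,j,l$ meet by a triangle with labels
$$\beta,\qquad \beta\pm(\varepsilon_j-\varepsilon_i),\qquad\beta\pm(\varepsilon_l-\varepsilon_i).$$
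The result is a prism with circuit $k$. The class $k'$ takes the values $0,\pm1$ on its labels and vanishes on $\beta$. The only two disjoint circles in a prism are its triangles, so $k'$ is a circuit too. Exactly two root structures contribute to (8), each with coefficient $\pm1$. They are $Q_{\{i\}},Q_{\{i,m\}}$ for the upper sign, and $Q_{\{j,l\}},Q_{\{j,l,m\}}$ for the lower sign.

Hence the fourteen differences $h_I=c(Q_I,k)-c(Q_I,k')$ agree up to sign. Choose a root $p=\varepsilon_i-\varepsilon_m$ with $k'(p)=0$. Then $t^p$ fixes $k$ and $k'$, so $t^ph_{\{m\}}=h_{\{i\}}=\pm h_{\{m\}}$. By (A1) all $h_I$ vanish, and $Q$ is one of the $Q_I$. □

From now on $g\geq5$. Let $L=L_0\oplus\mathbb Z\beta_1\oplus\mathbb Z\beta_2$, and let $R_0$ be an irreducible root structure on $L_0$.

- **Step 2** For small $\mu_1$, the restriction of $\varphi(R_0(\beta_1,\mu_1),\beta_2)$ to $L_0$ is minuscule. If all the tensors $\varphi$ are minuscule, then for all minuscule $\mu_1,\mu_2\in L_0^*$,
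$$\sum_{\nu|L_0=\mu_2}c(R_0(\beta_1,\mu_1),\beta_2,\nu)=\sum_{\nu|L_0=\mu_1}c(R_0(\beta_2,\mu_2),\beta_1,\nu). \tag{9}$$
Here $\nu$ is minuscule, and a side is read as zero if its $R_0(\beta_i,\mu_i)$ is undefined because $\mu_i$ is not small.

*Proof.* Join $O_{\beta_1}$ and $O_{\beta_2}$ by bridges to an $L_0$-graph $G_0$. We can evaluate $w$ on the result by removing either circle first. Use (2), and compare the coefficients of $Z_{R_0}(G_0)$ by the uniqueness in Theorem 2. This gives, in $L_0^*\otimes L_0^*\otimes W$,
$$\sum_{\mu_1\text{ small}}\mu_1\otimes\varphi(R_0(\beta_1,\mu_1),\beta_2)|_{L_0}=\sum_{\mu_2\text{ small}}\varphi(R_0(\beta_2,\mu_2),\beta_1)|_{L_0}\otimes\mu_2 .$$
For $p\in L_0$, let $t_i^p$ send $\beta_i$ to $\beta_i-p$ and fix the other two summands. These transvections commute. By Claim 2.3, each side has a unique expansion in the tensors $\nabla_i(t_1)\otimes\nabla_j(t_2)$.

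By equivariance, the left side is the sum of $\nabla_i(t_1)\otimes\varphi(R_0(\beta_1,\omega_i),\beta_2)|_{L_0}$ over the small $\omega_i$. In the same way, the right side involves only the $\nabla_j(t_2)$ with $\omega_j$ small. This proves the first assertion. Comparing coefficients and using (6) gives (9). □

- **Step 3** Every $\varphi(R,\beta)$ is minuscule.

*Proof.* In type $A$ all fundamental weights are minuscule. The remaining case for $g=5$ is the following, which we prove in Section 4.

**Proposition 3.1.** *If $g=5$ and $R$ has type $D_4$, then $\varphi(R,\beta)$ is minuscule.*

Let $g\ge6$, and let $R$ have type $D$ or $E$. The lattice $D_4$ has no proper even overlattice. So any $D_4$ subsystem spans a summand, and is a subdiagram for some choice of simple roots. Delete an end node outside this subdiagram to get $R_0$. By Step 2 and (6), the restriction of $\varphi(R,\beta)$ to the $D_4$ subsystem is minuscule. It remains to show:

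**Claim 3.2.** *Let $R$ have type $D$ or $E$. If $\varphi\in M^*\otimes W$ is minuscule on every $D_4$ subsystem, then $\varphi$ is minuscule.*

*Proof.* [of Claim 3.2] Suppose not. Subtract the minuscule part, apply a suitable $K$-linear map $W\to K$, and clear denominators. By Claim 2.3, the leading coefficient $\lambda$ is a nonzero combination of non-minuscule fundamental weights.

Call a root *central* if it is the middle simple root of a $D_4$ subsystem, for the chosen order. The argument of Claim 2.3, applied to that subsystem with coefficients in $\mathbb Q[M]$, shows that $\lambda$ vanishes on central roots. We get a contradiction by proving that any $\lambda$ with this property is a combination of minuscule fundamental weights.

The minuscule fundamental weights do vanish on central roots, since a central root occurs twice in the highest root of its $D_4$. So we may assume that $\lambda$ vanishes at the minuscule nodes. By induction on the rank, it also vanishes at each node which is non-minuscule in a proper subdiagram of type $D$ or $E$. Use the subdiagrams
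$$D_{r-1}\subset D_r\ (r\ge5),\qquad D_5,\,D_5\subset E_6,\qquad D_6,\,E_6\subset E_7,\qquad D_7,\,E_7\subset E_8 .$$
In each case, and also for $D_4$, the only node left is the one not orthogonal to the highest root $\theta$. So $\lambda$ is a multiple of $\theta$. All roots are conjugate, so $\theta$ lies in some $D_4$ subsystem. It is the highest root of that subsystem, and has inner product 1 with its central root. Hence $\lambda=0$. □

This completes Step 3. □

- **Step 4** We may assume that $\varphi(R,\beta)=0$ whenever $R$ has type $D$ or $E$.

*Proof.* Let $Q=\{\pm\varepsilon_i\pm\varepsilon_j\}$ have type $D_g$. Its subsystems of type $D_{g-1}$ span the lattices $M_a=L\cap\varepsilon_a^\perp$. For distinct $a,b,i$, apply (9) with
$$L_0=M_a\cap M_b,\qquad \beta_1=\varepsilon_a+\varepsilon_i,\qquad\beta_2=\varepsilon_b+\varepsilon_i,\qquad \mu_1=\mu_2=\varepsilon_i .$$
Spinor weights restrict to spinor weights, so each side has one term. We get $c(Q,M_b)=c(Q,M_a)$. Call the common value $c(Q)$.

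Let $Q$ have type $E_g$, with $g=6,7,8$ and simple roots $\alpha_i$. Let $L_0$ be spanned by $\alpha_1,\dots,\alpha_{g-2}$, and put $\beta_1=\alpha_{g-1}$ and $\beta_2=\alpha_{g-1}+\alpha_g$. These pair with $L_0$ by the same weight $\mu$, of norm $\frac65,\frac54,\frac43$ respectively. Apply (9) with $\mu_1=\mu_2=\mu$. All minuscule weights of $D_5,E_6,E_7$ are small, so each $\nu$ in (9) defines a positive definite form on $L$. For this form, the component of $\beta_1+\beta_2$ orthogonal to $L_0$ has norm
$$4+2(\beta_1,\beta_2)-4(\mu,\mu)>0 .$$
This forces $(\beta_1,\beta_2)=1$, so again each side has one term. Thus $c(Q,M)=c(Q,s_{\alpha_g}M)$ for $M=L_0\oplus\mathbb Z\beta_1$. This holds for every choice of simple roots, and the other simple reflections preserve $M$. Hence $c(Q,\cdot)$ is constant on the Weyl orbit of $M$. Call its value $c(Q)$. This orbit contains every hyperplane that meets $Q$ in a system of the same type as $M$ does. (For $E_6$, the longest element exchanges the two $D_5$ subdiagrams.)

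Subtract $\sum Z_Q\,c(Q)$ from $w$, summing over all $Q$ of types $D$ and $E$. By (7), the coefficients $c(R,\beta,\nu)$ now vanish for the vector weights of $D_{g-1}$, and for all minuscule weights of $D_4,D_5,E_6,E_7$. The system $E_8$ has no minuscule weights.

There remain the spinor weights of $R=D_{g-1}$, for $g\ge7$. Omit one coordinate to get $R_0=D_{g-2}$, and apply (9) with $R=R_0(\beta_1,\mu_1)$ and $\mu_2$ a spinor weight. If $\mu_2$ is small then $R_0(\beta_2,\mu_2)$ has type $E$. So the right side is zero in all cases. Hence changing the sign of one coordinate of $\nu$ changes the sign of $c(R,\beta,\nu)$. Changing two coordinates gives $t^pc(R,\beta,\nu)=c(R,\beta,\nu)$ for a root $p$. By (A1), $c(R,\beta,\nu)=0$. □

- **Step 5** For $R$ of type $A_{g-1}$ we now have $c(R,\beta,\nu_I)=0$ whenever $2\le|I|\le g-2$.

*Proof.* Here $I\subset\{1,\dots,g\}$ and $\nu_I=\sum_{i\in I}\varepsilon_i$. Let $2\le|I|\le g-3$ and $i\notin I$. Omit the coordinate $i$ to get $R_0=A_{g-2}$, and apply (9) with $R=R_0(\beta_1,\mu_1)$ and $\mu_2=\nu_I$. If $\mu_2$ is small, the diagram of $R_0(\beta_2,\mu_2)$ has a branch node. So the right side vanishes by Step 4, and
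$$c(R,\beta,\nu_I)+c(R,\beta,\nu_{I\cup\{i\}})=0 .$$
Using this twice, we see that the coefficient does not change when an element $j$ of $I$ is replaced by $i$. It is therefore fixed by $t^{\varepsilon_i-\varepsilon_j}$, and vanishes. The displayed equation then covers $|I|=g-2$. □

To finish, let $Q=\{\varepsilon_i-\varepsilon_j\}$ have type $A_g$, and put $M_a=L\cap\varepsilon_a^\perp$. Apply (9) with $L_0=M_a\cap M_b$, $\beta_1=\varepsilon_a-\varepsilon_i$, $\beta_2=\varepsilon_b-\varepsilon_i$ and $\mu_1=\mu_2=-\varepsilon_i$. Each side has two terms, and one of them vanishes by Step 5. So $c(Q,M_a)$ does not depend on $a$. Call it $c(Q)$, and subtract $\sum Z_Q\,c(Q)$ over all $Q$ of type $A_g$. By (7), all $\varphi(R,\beta)$ now vanish. By Lemma 2.1(a), so does $w$. This proves Theorem 2. □

# 4. Proof of Proposition 3.1

Let $L=M\oplus\mathbb Z\beta$ with $M$ of rank 4. The only non-minuscule fundamental representation of $D_4$ is the adjoint one. For $R$ of type $D_4$ on $M$, put
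$$e(R)=c_{\mathrm{ad}}(R,\beta,0).$$
This function is $GL(M)$-equivariant, and we must show that it vanishes. We will turn it into a map from the Steinberg module.

The following consequence of (A1) is used three times. Suppose that a subgroup of $GL(L)$ acts on an affine space over $W$, compatibly with its action on $W$. Then each nontrivial transvection in it has exactly one fixed point, and commuting transvections have the same one. So a nontrivial abelian group of transvections has a unique fixed point. The same holds for $SL(N)$, for a summand $N$ of rank 3, because the commutation graph of its six elementary generators is connected.

- **Step 1** For every basis $a,b,\gamma,\zeta$ of $M$,
$$\sum_R(\zeta,\gamma)(\zeta,r)\,e(R)=0,\qquad r=(\gamma,b)a-(\gamma,a)b. \tag{10}$$
The sum is over the $R$ of type $D_4$ that contain $a,b,a+b,\gamma,\zeta$, and the inner products are those of $R$.

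*Proof.* On three disjoint arcs of $O_\beta$ attach a chord labelled $\zeta$, a chord labelled $\gamma$, and a tripod labelled $a,b,-a-b$. Keep the label $\beta$ between the arcs. The two cyclic orders of the arcs give two $L$-graphs $G_1,G_2$.

Let $G_0$ be the graph without the chord $\zeta$. Each $G_i$ is obtained by inserting that chord on an edge of $G_0$ labelled $\beta$. Let $\tau$ be the transvection $\zeta\mapsto\zeta-\beta$ fixing $a,b,\gamma,\beta$. Apply IHX to the bridge of $G_0*_{\beta,\zeta}O_\zeta$. Up to a sign independent of $i$, the result is the difference between $G_i$ and the graph with $\zeta$ replaced by $-\zeta$. The latter is $\tau G_i$, as one sees by exchanging the two edges of its bigon. Thus $(1-\tau)(G_1-G_2)=0$, and $w(G_1)=w(G_2)$.

Now apply (4) along the original circle. We have
$$Z_{R,V,\mu}(G_1-G_2)=\pm\operatorname{tr}_{V_\mu}(X_\zeta X_\gamma Y-X_\gamma X_\zeta Y),$$
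where $X_\zeta,X_\gamma,Y$ are the endomorphisms of $V_\mu$ given by the chords and the tripod. This vanishes if $\dim V_\mu\le1$. In rank 4, the only larger weight space of a basic representation is the Cartan subalgebra in the adjoint representation of $D_4$. There, provided the five labels are roots,
$$X_\gamma h=(\gamma,h)\gamma,\qquad X_\zeta h=(\zeta,h)\zeta,\qquad Yh=\pm(a,h)(a+b).$$
The last sign is computed in $\mathfrak{sl}_3$, so it does not depend on $R$. The trace is $\pm(\zeta,\gamma)(\zeta,r)$, and (10) follows. □

Fix a decomposition $M=N\oplus\mathbb Z\zeta$. From now on $t^p$, for $p\in N$, is the transvection $\zeta\mapsto\zeta-p$ fixing $N$ and $\beta$.

A *superbase* of $N$ is a set of four vectors with sum zero, any three of which form a basis. We identify it with its negative. A structure $S=\{\pm\varepsilon_i\pm\varepsilon_j\}$ of type $A_3=D_3$ on $N$ contains three superbases: $\mathbf v_1=\{\varepsilon_1\pm\varepsilon_2,\,-\varepsilon_1\pm\varepsilon_3\}$, and its cyclic permutations $\mathbf v_2,\mathbf v_3$. The structures of type $D_4$ that contain $S$ and $\zeta$ are the six $S(\zeta,\pm\varepsilon_i)$. Put
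$$\hat e(S,\mathbf v_i)=e(S(\zeta,\varepsilon_i))+e(S(\zeta,-\varepsilon_i))=z_i\,t^{-\varepsilon_1}e(S(\zeta,\varepsilon_1)),\qquad z_i=t^{\varepsilon_i}+t^{-\varepsilon_i}. \tag{11}$$
Note that $z_it^{-\varepsilon_1}$ and $z_iz_j$ lie in $\mathbb Q[N]$.

- **Step 2** There are $SL(N)$-equivariant functions $\eta,\kappa$ with $\hat e(S,\mathbf v)=\eta(\mathbf v)-\kappa(S)$.

*Proof.* We use Voronoi's theorem in rank 3 [Vor]. The simplicial cones spanned by $\{v\otimes v:v\in S\}$, for $S$ of type $A_3$, give a locally finite face-to-face tiling of the open convex cone of positive definite symmetric tensors. Each wall contains exactly one superbase. A face of codimension two is spanned either by a superbase, or by an $A_2$ system and one more root.

To the passage from $S$ to $S'$, through a wall with superbase $\mathbf v$, assign $\hat e(S,\mathbf v)-\hat e(S',\mathbf v)$. Around a face of the first kind these elements clearly add up to zero.

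Consider a face of the second kind. Let $a_j$, $j\in\mathbb Z/6$, be the roots of the $A_2$ system in cyclic order, with $a_0=a$ and $a_2=b$, and let $\gamma$ be the other root. The cones around the face are $S_0,\dots,S_5$, where $(\gamma,a_j)=(\gamma,a_{j+1})=-1$ in $S_j$. The wall between $S_{j-1}$ and $S_j$ has the superbase
$$\mathbf w_j=\{\gamma,\ a_{j-1},\ a_{j+1},\ -\gamma-a_j\}.$$
Since $a\wedge b=a_j\wedge a_{j+1}$, the vector $r$ of (10) equals $a_{j+1}-a_j$ in $S_j$. Choose coordinates in $S_j$ with $\gamma=\varepsilon_1+\varepsilon_2$ and $r=\varepsilon_1-\varepsilon_2$. Then $\mathbf v_1=\mathbf w_{j+1}$ and $\mathbf v_2=\mathbf w_j$. The terms of (10) in which $R\cap N$ is not one of the $S_j$ have $r=0$. So (10) reads
$$\sum_j\big(\hat e(S_j,\mathbf w_{j+1})-\hat e(S_j,\mathbf w_j)\big)=0 .$$
Thus the assigned elements add up to zero around this face too.

The open cone is simply connected. Hence the assigned elements have the form $\kappa(S')-\kappa(S)$, for a function $\kappa$ which is unique up to a constant in $W$. Choose the $\kappa$ fixed by $SL(N)$. Then $\eta(\mathbf v)=\kappa(S)+\hat e(S,\mathbf v)$ does not depend on $S\supset\mathbf v$. □

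Define an equivariant function on superbases by
$$f(\mathbf v)=\prod_{v\in\mathbf v}(t^v-1)^{-1}\,\eta(\mathbf v).$$
The product is unchanged if $\mathbf v$ is negated. For $\mathbf v_i\subset S$ we have $\prod_{v\in \mathbf v_i}(t^v-1)=\prod_{j\ne i}(z_i-z_j)$. By (11), $\eta(\mathbf v_i)$ is an affine function of $z_i$. Its second divided difference vanishes, that is,
$$f(\mathbf v_1)+f(\mathbf v_2)+f(\mathbf v_3)=0. \tag{12}$$
It suffices to prove that $f=0$. For then $\hat e(S,\mathbf v_1)=\hat e(S,\mathbf v_2)$, and (11) and (A1) give $e(S(\zeta,\varepsilon_1))=0$. Every $R$ of type $D_4$ has this form for some decomposition of $M$.

We pass to the dual lattice. A *simplex* is an ordered tuple of points of $N^*$ whose differences from the first point are part of a basis. Cochains take values in $W$ and are alternating and translation invariant. We write $d$ for the coboundary.

The linear parts of the barycentric coordinates of a tetrahedron $\sigma$ form a superbase $\mathbf v(\sigma)$ of $N$. Put $F(\sigma)=\pm f(\mathbf v(\sigma))$, the sign being the orientation of $\sigma$. This is an $SL(N)$-equivariant cochain, and $F(-\sigma)=-F(\sigma)$. A triangle is *transverse* to a vector $u$ if two of its sides form a basis together with $u$.

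- **Step 3** For each primitive $\pm u\in N^*$ there is a cochain $x_u$, defined on the triangles transverse to $u$ and equal to zero on those with a side $\pm u$, such that $dx_u=F$ on every tetrahedron with an edge $\pm u$. The family $(x_u)$ is equivariant, and $x_u(-\Delta)=-x_u(\Delta)$.

*Proof.* Let $\Delta=(p_0,p_1,p_2)$ be transverse to $u$, and let $\tau_i\Delta$ be obtained by replacing $p_i$ with $p_i+u$. We must solve
$$x_u(\tau_i\Delta)-x_u(\Delta)=F(p_0,p_1,p_2,p_i+u).$$
Up to translation, the triangles with a given projection along $u$ form one free orbit of the group $U\cong\mathbb Z^2$ of transvections $m\mapsto m+\ell(m)u$, $\ell(u)=0$. Regard them as the vertices of the triangular tiling of the plane, with edges from $\Delta$ to $\tau_i\Delta$.

Going around a tile means raising the three vertices in some order. This sweeps out three equally oriented tetrahedra. Their successive edge vectors are $(m_1,m_2,u)$, $(m_1,u,m_2)$ and $(u,m_1,m_2)$, for some basis $m_1,m_2,u$. Let $\xi_1,\xi_2,\xi_3$ be the dual basis. The three superbases consist of the sides of the three 4-cycles through the points $0,\xi_1,\xi_2,\xi_3$. They are the superbases of one $A_3$ structure, so the sum of $F$ around the tile is zero by (12).

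Thus a solution exists on each orbit, and is unique up to a constant. Choose the one fixed by $U$. The remaining assertions follow from its uniqueness. □

Since $x_u$ is alternating and odd, $x_u(p_0,p_1,p_2)$ depends only on the unordered triple of sides $\{p_1-p_0,\,p_2-p_1,\,p_0-p_2\}$. A 1-cochain is an odd function of a vector, and its coboundary is the sum of its values on the three sides.

- **Step 4** Let $u,u'$ be part of a basis. There is a 1-cochain $y_{uu'}$, defined on the vectors that complete $u,u'$ to a basis and equal to zero on their span, such that
$$dy_{uu'}=x_u-x_{u'} \tag{13}$$
on every face of every tetrahedron with edges $\pm u$ and $\pm u'$. The family $(y_{uu'})$ is equivariant, antisymmetric in $u,u'$, and independent of their signs.

*Proof.* The vectors $m$ with $\det(u,u',m)=1$ form a square grid. Equation (13), for the triangles with sides $\{u,m,-m-u\}$ and $\{u',m,-m-u'\}$, prescribes the increments of $y_{uu'}$ along the edges of the grid. The four triangles belonging to a square are the faces of a tetrahedron with opposite edges $u,u'$. The increments around the square add up to zero, because $d(x_u-x_{u'})=0$ on this tetrahedron.

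So a solution exists and is unique up to a constant. Choose the one fixed by the transvections that fix $u$ and $u'$, and extend it as an odd function. Uniqueness gives the stated symmetries.

If $u,u'$ are adjacent edges of a tetrahedron, then (13) holds trivially on the face containing both. It holds by construction on two further faces. It holds on the fourth because both sides have zero coboundary. □

- **Step 5** For a basis $u_1,u_2,u_3$, define $\lambda(u_1,u_2,u_3)\in\operatorname{Hom}(N^*,W)$ by
$$u_1\mapsto y_{u_2u_3}(u_1),\qquad u_2\mapsto y_{u_3u_1}(u_2),\qquad u_3\mapsto y_{u_1u_2}(u_3).$$
Then $\lambda$ defines an equivariant map $\mathrm{St}\to N\otimes W$.

*Proof.* Only relation (1) needs checking. Let $u+u'+u''=0$, and let $\Lambda$ be the sum $\lambda(u,u',m)+\lambda(u',u'',m)+\lambda(u'',u,m)$.

We have $\Lambda(m)=s(m)$, where $s=y_{uu'}+y_{u'u''}+y_{u''u}$. Apply (13) to the face $(0,u,u+m)$ of the tetrahedron $(0,u,u+u',u+m)$. It gives $ds=0$ on that face, so $s(m+u)=s(m)$. But $s(m+u)$ is the image of $s(m)$ under a nontrivial transvection. Hence $s(m)=0$.

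Let $\Delta$ be the triangle with sides $u,u',u''$. Using $u=-u'-u''$ and (13), we find
$$\Lambda(u)=y_{u'm}(u)+y_{u'm}(u'')-y_{u''m}(u)-y_{u''m}(u')=dy_{u'm}(\Delta)-dy_{u''m}(\Delta).$$
Both terms on the right equal $-x_m(\Delta)$, so $\Lambda(u)=0$. By symmetry $\Lambda(u')=0$. □

By (A2), $\lambda=0$. So all $y_{uu'}$ vanish. If $\Delta$ is transverse to $u'$ and has a side $u$, then (13) gives $x_{u'}(\Delta)=0$. Hence $F=0$ and $f=0$. This proves Proposition 3.1. □

# 5. Proof of Theorem 1

A leg on an edge labelled $v$ may be recorded as a factor $v$. This gives the known isomorphism ([Ku, Lemma 3.1], see also [MO])
$$\mathcal B_{g,n}\cong\big(\mathcal D(L)\otimes S^nL_{\mathbb Q}\big)_{GL(L)} . \tag{14}$$

We also need the following fact. Let $V$ be the irreducible representation of $SL_3$ with highest weight $a\omega_1+b\omega_2$. If $a\ne b$, then
$$\dim\operatorname{Hom}_{SL_3(\mathbb Z)}(\mathrm{St},V)=O(a+b). \tag{15}$$
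Indeed, this space is dual to $H^3(SL_3(\mathbb Z);V^*)$ by Borel–Serre duality [BS]. Since $V$ is not self-dual, that group injects into the cohomology of the Borel–Serre boundary [BHHM, Corollary 18]. The boundary cohomology is computed from a bounded number of pieces. Each is at most one dimensional, or is a cohomology group of $GL_2(\mathbb Z)$ with coefficients of dimension at most $a+b+2$ [BHHM, §§2–4].

Fix finite dimensional spaces $X_n$. For a sequence of finite dimensional spaces $A_n$, put
$$[A_n]=\prod_n\operatorname{Hom}(X_n,A_n)\Big/\{\text{sequences of maps of rank }O(n^{g-2})\}.$$
This is an exact functor, since exact sequences of vector spaces split. It vanishes if $\dim A_n=O(n^{g-2})$. The converse holds if each $A_n$ is a summand of $X_n$. Let $T_n=(S^nL_{\mathbb Q})^*$.

**Claim 5.1.** *The module $W=[T_n]$ is admissible.*

*Proof.* [of Claim 5.1] Write $L=M\oplus\mathbb Z\beta$. On $S^nL_{\mathbb Q}$, the element $t^p$ acts as $\exp(-p\,\partial_\beta)$. So a nonzero element of $\mathbb Q[M]$ acts as $\sum_{j\ge j_0}f_j\partial_\beta^j$, with $f_j\in S^jM_{\mathbb Q}$ independent of $n$ and $f_{j_0}\ne0$. By considering the highest power of $\beta$, we see that its kernel consists of polynomials of degree less than $j_0$ in $\beta$. Hence its kernel and cokernel have dimension $O(n^{g-2})$. Dualizing gives (A1).

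Since $\mathrm{St}$ is finitely presented, (A2) follows once $\operatorname{Hom}_{SL(N)}(\mathrm{St},E\otimes T_n)$ has dimension $O(n^{g-2})$. We have $T_n=\bigoplus_mS^mN^*_{\mathbb Q}\otimes S^{n-m}N'^*_{\mathbb Q}$. The module $E\otimes S^mN^*_{\mathbb Q}$ has at most $\dim E$ irreducible summands, and their highest weights lie at bounded distance from that of $S^mN^*_{\mathbb Q}$. For large $m$ none of them is self-dual, so by (15) this module contributes $O(m+1)$. The total is $O(n)$ if $g=3$, and $O(n^2\cdot n^{g-4})$ if $g\geq4$. □

*Proof.* [of Theorem 1] Let $\mathcal M$ be the vector space with basis the irreducible root structures on $L$, and define $\Phi:\mathcal D(L)\to\mathcal M$ by $\Phi(G)=\sum_QZ_Q(G)\,Q$. It induces maps
$$\Phi_n^*:\operatorname{Hom}_{GL(L)}(\mathcal M,T_n)\to\operatorname{Hom}_{GL(L)}(\mathcal D(L),T_n).$$
Take $X_n=\ker\Phi_n^*\oplus\operatorname{coker}\Phi_n^*$. The modules $\mathcal D(L)$ and $\mathcal M$ are finitely presented, so taking homomorphisms from them commutes with $[\,\cdot\,]$. By Theorem 2 and Claim 5.1, $[\Phi_n^*]$ is bijective. Hence $\dim X_n=O(n^{g-2})$.

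It remains to compare $\Phi$ with the Lie algebra weight systems. Evaluate the legs on the Cartan subalgebra, and decompose $\mathfrak g_R$ into weight spaces on every edge. In terms of (14), and up to a sign depending only on conventions,
$$\rho_R(G\otimes f)=\sum_{\pi:L\to\mathbb ZR}Z_R(\pi G)\,\pi(f). \tag{16}$$
Here $\pi$ runs over all homomorphisms, and $Z_R(\pi G)$ is the contraction in which each label $v$ is replaced by $\pi(v)$. We split the sum into three parts.

The isomorphisms $\pi$ give a map $\Phi_R$. Under (14), $\bigoplus_R\Phi_R$ is the transpose of $\Phi_n^*$. So its kernel and cokernel have dimension $O(n^{g-2})$.

Any other injective $\pi$ that contributes maps $L$ onto the lattice of a proper irreducible subsystem $R'\subset R$ of rank $g$. These terms factor through the $\Phi_{R'}$ with $|R'|<|R|$. Including them composes $\bigoplus_R\Phi_R$ with a unitriangular automorphism of the target.

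The terms with $\pi$ not injective take values in the sum of the spaces $S^n(H)$, where $H$ runs over the finitely many hyperplanes of $\mathfrak h_R$ spanned by roots. They give a map of rank $O(n^{g-2})$. This proves the theorem. □

*Proof.* [of Corollary 1.1] The only scalars in $\operatorname{Aut}R$ are $\pm1$. Every other element has trace $O(n^{g-2})$ on $S^n(\mathfrak h_R)$. Average the traces and apply Theorem 1. □

*Proof.* [of Corollary 1.2] Formula (16) holds for $R$ of any rank. For a given $G$, the form pulled back by a contributing $\pi$ takes values in $[-2,2]$ on pairs of labels. So $\ker\pi$ belongs to a finite set that does not depend on $R$. There are finitely many graphs up to $GL(L)$. Hence the terms with $\pi$ not injective vanish, for all $R$ at once, on a subspace of $\mathcal B_{g,n}$ of codimension $O(n^{g-2})$.

Irreducible subsystems of $A_r$ and $D_r$ have type $A$ or $D$. So for these algebras the remaining terms factor through the $\Phi_R$ of types $A_g$ and $D_g$. Together with Theorem 1, this shows that the limit in question is $1/(m_g|\operatorname{Aut}E_g|)$ for $g=6,7,8$, and $0$ otherwise. The three orders are $103680$, $2903040$ and $696729600$, which gives the stated values. □

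# References

[BHHM] J. Bajpai, G. Harder, I. Horozov, M. Moya Giusti, *Boundary and Eisenstein cohomology of $SL_3(\mathbb Z)$*, Math. Ann. 377 (2020); arXiv:1812.03734.

[BN] D. Bar-Natan, *On the Vassiliev knot invariants*, Topology 34 (1995), 423–472.

[BS] A. Borel, J.-P. Serre, *Corners and arithmetic groups*, Comment. Math. Helv. 48 (1973), 436–491.

[Bo] N. Bourbaki, *Groupes et algèbres de Lie*, Chapters IV–VIII.

[By] V. A. Bykovskii, *Generating elements of the annihilating ideal for modular symbols*, Funct. Anal. Appl. 37 (2003).

[CP] T. Church, A. Putman, *The codimension-one cohomology of $SL_n\mathbb Z$*, Geom. Topol. 21 (2017).

[Da1] O. Dasbach, *On the combinatorial structure of primitive Vassiliev invariants II*, J. Combin. Theory Ser. A 81 (1998).

[Da2] O. Dasbach, *On the combinatorial structure of primitive Vassiliev invariants III: a lower bound*, Commun. Contemp. Math. 2 (2000), 579–590.

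[GL] S. Garoufalidis, J. Levine, *On finite type 3-manifold invariants IV: comparison of definitions*, arXiv preprint, September 1995.

[Go] A. B. Goncharov, *Multiple polylogarithms, cyclotomy and modular complexes*, Math. Res. Lett. 5 (1998); arXiv:1105.2076.

[Ko] M. Kontsevich, *Vassiliev's knot invariants*, Adv. Soviet Math. 16 (1993), 137–150.

[Ku] G. Kuperberg, *Odd Vassiliev invariants vanish at four loops*, arXiv:2608.11334.

[Le] T. T. Q. Le, *An invariant of integral homology 3-spheres which is universal for all finite type invariants*, Amer. Math. Soc. Transl. Ser. 2, 179 (1997).

[MO] D. Moskovich, T. Ohtsuki, *Vanishing of 3-loop Jacobi diagrams of odd degree*, J. Combin. Theory Ser. A 114 (2007); arXiv:math/0511602.

[Vo] P. Vogel, *Algebraic structures on modules of diagrams*, J. Pure Appl. Algebra 215 (2011).

[Vor] G. Voronoi, *Sur quelques propriétés des formes quadratiques positives parfaites*, J. Reine Angew. Math. 133 (1908), 97–178.
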